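# Discontinuous characters on $B_0$-algebras and Johnson's theorem for Fréchet algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Assuming the continuum hypothesis, we construct a discontinuous character on a commutative complete metrizable locally convex algebra of entire functions. Under this hypothesis, Mazur's problem, the general form of Michael's problem, has a negative answer. We also prove, in ZFC, that every semisimple Fréchet algebra, commutative or not, has a unique complete metrizable algebra topology.

## 1. Introduction

Algebras are complex. An *$F$-algebra* is a complete metrizable topological algebra. It is a *$B_0$-algebra* if it is locally convex, and a *Fréchet algebra* if its topology is given by submultiplicative seminorms (see [D2, Z]). A *character* is a nonzero multiplicative linear functional.

Automatic continuity theory begins with two facts about Banach algebras: characters are continuous, and a semisimple algebra has at most one complete algebra norm, up to equivalence. We study how far these facts extend.

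### Characters

Is every character on an $F$-algebra, or at least on a commutative $B_0$-algebra, continuous? The continuity question is traditionally attributed to Mazur (see [HN]), and we call this general form *Mazur's problem*. Its commutative Fréchet case is Michael's problem [M].

The best previous result is Acuaviva's recent theorem [A] that every character on a commutative Fréchet algebra is continuous. It followed work of Arens [Ar], Dixon and Esterle [DE], and others. Without submultiplicative seminorms, positive results have required extra hypotheses, such as real scalars [NW] or a condition on powers of elements [HN]. To our knowledge, no $F$-algebra with a discontinuous character was known under any set-theoretic hypothesis.

Put $\ell(z)=\log(e+|z|)$. Call an entire function $f$ on $\mathbb C^n$ *slow* if for every $\varepsilon>0$ there is $C_\varepsilon$ such that
$$|f(z)|\le C_\varepsilon\exp\big(\ell(z)^{1+\varepsilon}\big)\qquad(z\in\mathbb C^n).$$
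Let $\mathbb C^\infty=\bigcup_n\mathbb C^n$ be the space of finitely supported sequences. Let $\mathcal A$ be the algebra of all functions on $\mathbb C^\infty$ whose restriction to every $\mathbb C^n$ is slow. Give it the increasing seminorms
$$p_n(f)=\sup_{z\in\mathbb C^n}|f(z)|\exp\big(-2^{-n}\ell(z)^{1+1/n}\big).$$

A function that is entire on every $\mathbb C^n$ belongs to $\mathcal A$ exactly when all $p_n(f)$ are finite. It follows that $\mathcal A$ is complete. Also $p_n(fg)\le p_{n+1}(f)p_{n+1}(g)$, and point evaluations separate the elements of $\mathcal A$. Thus $\mathcal A$ is a commutative unital semisimple $B_0$-algebra. The coordinate functions $z_j$ tend to $0$ in $\mathcal A$, because $p_n(z_j)=0$ for $j>n$.

**Theorem A.** *Assume the continuum hypothesis (CH). For every complex sequence $(c_j)$ there is a character $\chi$ on $\mathcal A$ with $\chi(z_j)=c_j$ for all $j$. In particular, the commutative $B_0$-algebra $\mathcal A$ has discontinuous characters.*

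Thus, if ZFC is consistent, it cannot prove Acuaviva's theorem with "submultiplicative" omitted. This is the same sense in which Dales and Esterle answered Kaplansky's question on homomorphisms from $C(K)$; see [D2].

### Uniqueness of topology

Johnson [J] proved uniqueness of the complete norm on semisimple Banach algebras. Uniqueness of the Fréchet algebra topology was proved by Carpenter [C] for commutative semisimple algebras. Fragoulopoulou [F] obtained uniqueness results for semisimple $Q$-algebras, that is, algebras whose quasi-invertible elements form an open set. The general noncommutative case is Question 9 of Dales's 1978 survey [D1].

An affirmative answer is announced in [P], as an application of a proposed solution of the noncommutative Michael problem. That solution uses the assertion [P, Lemma 2.3] that the $\ell^1$-algebras of the free commutative monoids on one and on countably many generators are isomorphic. They are not, since their character spaces are a disc and a Hilbert cube. Our proof is independent of [P].

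**Theorem B.** *Let $\theta$ be a homomorphism from an $F$-algebra $A$ onto a semisimple Fréchet algebra $B$. If $\theta$ is discontinuous, then $B$ has a central idempotent $u$ such that $uB$ is a full matrix algebra $M_d(\mathbb C)$ and $a\mapsto u\theta(a)$ is discontinuous.*

*Consequently, $\theta$ is continuous if its kernel is closed, or if $B$ has no nonzero finite-dimensional ideal. In particular, every semisimple Fréchet algebra has a unique $F$-algebra topology.*

Theorem B does not use CH. Theorem A shows that under CH its exceptional case occurs, already for $B=\mathbb C$.

We leave two questions open: whether CH can be removed from Theorem A, and whether all characters on noncommutative Fréchet algebras are continuous.

### The idea of Theorem A

Acuaviva substitutes algebra elements into entire maps that omit balls. However, a commutative $B_0$-algebra on which all entire functions operate is already a Fréchet algebra [MRZ]. Maps of sufficiently slow growth behave much more like polynomials, as in the Casorati–Weierstrass theorems of Sibony and Wong [SW].

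We assign values to the elements of $\mathcal A$ one at a time, each time passing to a component of a generic level set. The main difficulty is to choose these components compatibly with infinitely many earlier choices. The following theorem, proved in ZFC, makes this possible. Slow manifolds are defined in Section 2.

**Theorem C.** *Let $X'\subset X\subset\mathbb C^N$ be slow manifolds, and let $f$ be a slow function that is nonconstant on $X'$. For almost every $\lambda\in\mathbb C$, every connected component of $X\cap\{f=\lambda\}$ meets $X'$.*

Sections 2 and 3 prove Theorem C, and Section 4 deduces Theorem A. Section 5 proves Theorem B and can be read independently.

## 2. Slow curves are parabolic

Slow functions form an algebra containing the polynomials. By Cauchy's estimates, this algebra is closed under partial differentiation. A map is *slow* if its components are.

A *slow manifold* in $\mathbb C^N$ is a connected component $X$ of a set
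$$\{G=0,\ h\ne0\},$$
where $G:\mathbb C^N\to\mathbb C^r$ and $h:\mathbb C^N\to\mathbb C$ are slow and $DG$ has rank $r$ at every point of $X$. We allow $r=0$. Such an $X$ is a nonempty closed submanifold of $\{h\ne0\}$, so it is Stein. A *slow curve* is a slow manifold of dimension one.

The following facts are immediate from the definition.

* **(S1)** Affine subspaces and products of slow manifolds are slow. A slow manifold in $\mathbb C^N$ is also one in $\mathbb C^{N+1}$.
* **(S2)** Let $X$, $G_1$ and $h_1$ be slow. Every component of $X\cap\{G_1=0,\ h_1\ne0\}$ along which $G_1|_X$ is a submersion is slow. In particular, if $h_1\not\equiv0$ on $X$, then $X\setminus\{h_1=0\}$ is a slow manifold of full measure in $X$.
* **(S3)** Let $\dim X=m$ and let $v:\mathbb C^N\to\mathbb C^m$ be slow. Then $v|_X$ is locally biholomorphic exactly where the slow function $J_v=\det D(G,v)$ is nonzero.

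Bézout-type bounds fail for general zeros of entire maps [CS]. We need them only for quantitatively nondegenerate zeros.

**Lemma 2.1.** *Let $\Phi:\mathbb C^n\to\mathbb C^n$ be slow. For all sufficiently large $R$, and all $c\in\mathbb C^n$, there are at most $(\log R)^{1/2}$ points $a$ with*
$$|a|\le R,\qquad \Phi(a)=c,\qquad|\det D\Phi(a)|\ge R^{-3}.$$

*Proof.* Put $L=\lceil(\log R)^{1/(4n)}\rceil$. For large $R$ we have $L\ge3$ and $|\Phi|\le R^L$ on $\{|z|\le R^3\}$. By Cauchy's estimates, $\|D\Phi\|$ and $\|D^2\Phi\|$ are at most $R^L$ on $\{|z|\le2R\}$.

Let $a$ be one of the points in question, and put $T=D\Phi(a)$. Then
$$\|T^{-1}\|\le\|T\|^{n-1}/|\det T|\le R^{nL}.$$
With $\delta=R^{-(n+1)L}$, Taylor's formula gives
$$|\Phi(z)-c-T(z-a)|\le\tfrac12R^L|z-a|^2\le\tfrac12|T(z-a)|\qquad(|z-a|\le\delta).\tag{1}$$
Hence the points in question are more than $\delta$ apart.

Let $P$ be the Taylor polynomial of $\Phi$ at $0$ of degree $d=(2n+3)L$. For $|z|\le2R$,
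$$|\Phi(z)-P(z)|\le R^L\sum_{k>d}(2/R^2)^k\le R^{-(2n+2)L}.$$
On the sphere $|z-a|=\delta/2$ we have $\frac12|T(z-a)|\ge\frac14R^{-(2n+1)L}$. Together with (1), this shows that
$$|P(z)-c-T(z-a)|<|T(z-a)|$$
on that sphere. By Rouché's theorem in several variables, $P-c$ has exactly one zero in the ball that it bounds.

These balls are disjoint. By Bézout's theorem, $P-c$ has at most $d^n=O((\log R)^{1/4})$ isolated zeros. ∎

A connected Riemann surface is *parabolic* if every subharmonic function on it that is bounded above is constant. We use the following standard equivalent condition [G, Theorem 5.1]:

> For every compact set $K$ there are compactly supported Lipschitz functions $\varphi_j$, equal to $1$ on $K$, whose Dirichlet integrals tend to $0$.

We call the $\varphi_j$ *cutoffs*.

**Proposition 2.2.** *Every slow curve is parabolic.*

*Proof.* Let $\Sigma\subset\mathbb C^N$ be a slow curve defined by $G$ and $h$. Choose a coordinate $v$ that is nonconstant on $\Sigma$, and put $J=J_v$ and $n=N+2$. The set
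$$\Gamma=\{(z,1/h(z),1/J(z)):z\in\Sigma,\ J(z)\ne0\}$$
is a closed curve in $\mathbb C^n$. It is biholomorphic to the complement of a discrete set in $\Sigma$, so it suffices to prove that $\Gamma$ is parabolic.

Write $x=(z,w_1,w_2)$. The curve $\Gamma$ lies in the zero set of the slow map
$$H=(G,\ w_1h-1,\ w_2J-1):\mathbb C^n\to\mathbb C^{n-1}.$$
Put $D_i=\det D(H,x_i)$. At a point of $\Gamma$ with $|x|\le R$, the determinant corresponding to the coordinate $v$ has modulus
$$|hJ^2|=|w_1w_2^2|^{-1}\ge R^{-3}.$$
By Cramer's rule, $(D_1,\dots,D_n)$ spans the tangent line of $\Gamma$.

Let $\Gamma_i$ be the part of $\Gamma\cap\{|x|\le R\}$ where $|D_i|=\max_j|D_j|$. On $\Gamma_i$, the area form is at most $n$ times the pullback of planar area by $x_i$. By Lemma 2.1 applied to $(H,x_i)$, the function $x_i$ takes each value at most $(\log R)^{1/2}$ times on $\Gamma_i$. Thus, for large $R$,
$$\operatorname{area}(\Gamma\cap\{|x|\le R\})\le n^2\pi R^2(\log R)^{1/2}.\tag{2}$$

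Define $\varphi_R$ to be $1$ for $|x|\le R$, to be $2-\log|x|/\log R$ for $R\le|x|\le R^2$, and to be $0$ beyond. It has compact support on $\Gamma$, and $|\nabla\varphi_R|\le(|x|\log R)^{-1}$. Its gradient is supported in $O(\log R)$ dyadic shells. By (2), each shell contributes $O((\log R)^{-3/2})$ to the Dirichlet integral. The total tends to $0$. ∎

## 3. Components of generic level sets

**Lemma 3.1.** *Let $X\subset\mathbb C^N$ and $Z\subset\mathbb C^{N+N'}$ be slow manifolds. Suppose the coordinate projection restricts to a submersion $q:Z\to X$. Then $q(Z)$ has full measure in $X$.*

*Proof.* We first note that a nonconstant holomorphic map from a parabolic surface to a Riemann surface covers almost all of every coordinate disc $D$ that its image meets. Indeed, the image $\Omega$ is open and parabolic. Take cutoffs on $\Omega$ equal to $1$ on a small disc in $\Omega\cap D$, and extend them by zero. By the Poincaré inequality they tend to $1$ in $L^2(D)$. Hence $D\setminus\Omega$ is null.

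We may assume $m=\dim X\ge1$. Put $U=q(Z)$, which is open, and let $x_0$ lie in its closure in $X$. Choose a linear map $v:\mathbb C^N\to\mathbb C^m$ that maps a neighbourhood $V$ of $x_0$ in $X$ biholomorphically onto a ball. Choose $\zeta\in Z$ with $a=q(\zeta)\in V$. Then choose an affine map $v'$, vanishing at $\zeta$, such that $(v\circ q,v')|_Z$ is locally biholomorphic at $\zeta$. Let $Z^\circ$ be the set where it is locally biholomorphic. Then $Z^\circ$ is slow by (S2) and (S3), and $J_v\ne0$ on $q(Z^\circ)$.

Let $\Lambda$ be a complex line through $v(a)$. The component through $\zeta$ of
$$Z^\circ\cap\{v\circ q\in\Lambda,\ v'=0\}$$
is a slow curve, hence parabolic. The map $q$ sends it nonconstantly into the Riemann surface $X\cap\{J_v\ne0,\ v\in\Lambda\}$. Its image meets the disc $V\cap v^{-1}(\Lambda)$ at $a$. Thus $U$ has full measure in that disc.

By Fubini's theorem over the lines $\Lambda$, the set $U$ has full measure in $V$. In particular, the closure of $U$ is open, so it equals $X$. Thus $x_0$ was an arbitrary point of $X$, and the lemma follows. ∎

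The next lemma is in the spirit of the work of Yamaguchi [Y] and Suzuki [Su] on Stein families of parabolic curves. We prove it using two standard results.

**Differentials of the third kind** [FK, §II.4]. Given two distinct points of a connected Riemann surface, there is a meromorphic $1$-form whose only poles are simple poles at these points, with residues $1$ and $-1$, and which is square integrable outside any neighbourhood of the poles.

**The Ohsawa–Takegoshi theorem** ([OT]; in this form, [Si, Theorem 3.1]). Let $W$ be a Stein manifold. Let $g$ be a bounded holomorphic function on $W$, with $dg\ne0$ along $W'=\{g=0\}$. Let $\mathcal L$ be a holomorphic line bundle with a metric whose local weights are continuous and plurisubharmonic. For every square integrable holomorphic $\mathcal L$-valued top-degree form $\omega$ on $W'$, there is such a form $\Omega$ on $W$ with $\Omega=\omega\wedge dg$ along $W'$.

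**Lemma 3.2.** *Let $W$ be a Stein manifold, $Z$ a connected complex manifold, and $(\tau,t):W\to Z\times\mathbb C$ a local biholomorphism. Suppose every component of every fibre $W_\zeta=\tau^{-1}(\zeta)$ is parabolic. Let $s_0,s_1$ be holomorphic sections of $\tau$ with $t\circ s_j=j$. If $s_0(\zeta)$ and $s_1(\zeta)$ lie in the same component of $W_\zeta$ for one $\zeta$, then they do so for almost every $\zeta$.*

*Proof.* Let $U$ be the set of these $\zeta$. It is open, because a path joining the sections in one fibre can be moved to all nearby fibres.

Every point of $Z$ has a coordinate polydisc $\Delta$ around it with the following property. For some $0<\delta<1/4$ there are open sets $T_j\supset s_j(\Delta)$, for $j=0,1$, that $(\tau,t)$ maps biholomorphically onto $\Delta\times\{|t-j|<2\delta\}$. We show that if $\Delta$ contains a point $\zeta^0\in U$, then $U$ has full measure in $\Delta$. As in Lemma 3.1, connectedness of $Z$ then finishes the proof.

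The manifold $W_\Delta=\tau^{-1}(\Delta)$ is Stein. The tubes $T_j'=T_j\cap\{|t-j|\le\delta\}$ are disjoint and closed in it. Let $\mathcal L$ be the line bundle of the divisor $H=s_0(\Delta)+s_1(\Delta)$, with canonical section $\sigma$. Define a metric on $\mathcal L$ by
$$|\sigma|=|t-j|/\delta\ \text{ on }T_j',\qquad|\sigma|=1\ \text{ elsewhere}.$$
On $T_j$, its weight in the frame $\sigma/(t-j)$ is $\log\max(\delta^2,|t-j|^2)$. Off the closed tubes, its weight in the frame $\sigma$ is $0$. These weights are continuous and plurisubharmonic. We identify holomorphic $\mathcal L$-valued forms with meromorphic forms having at most simple poles along $H$.

On the component of $W_{\zeta^0}$ containing both marked points, take a differential $\omega$ of the third kind with poles at these points. Extend it by zero to the other components. It is square integrable as an $\mathcal L$-valued form. Apply the Ohsawa–Takegoshi theorem once for each coordinate $\zeta_1,\dots,\zeta_d$ of $\Delta$. We obtain a form
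$$F\,dt\wedge d\zeta_1\wedge\dots\wedge d\zeta_d$$
on $W_\Delta$ that has at most simple poles along $H$, is square integrable outside the tubes, and satisfies $F\,dt=\omega$ on $W_{\zeta^0}$.

The residue $\rho(\zeta)=(tF)(s_0(\zeta))$ is holomorphic on $\Delta$ and nonzero at $\zeta^0$. Hence $\rho(\zeta)\ne0$ for almost every $\zeta\in\Delta$. By Fubini's theorem, $F\,dt$ is also square integrable on $W_\zeta$ outside the tubes for almost every $\zeta$. Fix a $\zeta$ with both properties.

Suppose $\zeta\notin U$. Then the component $\Sigma$ of $W_\zeta$ through $s_0(\zeta)$ misses $T_1$, so $F\,dt$ has exactly one pole on $\Sigma$. Take cutoffs $\varphi_k$ on $\Sigma$ equal to $1$ on $\Sigma\cap T_0'$. Stokes' theorem and the Cauchy–Schwarz inequality give
$$2\pi|\rho(\zeta)|=\Big|\int_\Sigma d\varphi_k\wedge F\,dt\Big|\le\|d\varphi_k\|_{L^2}\,\|F\,dt\|_{L^2(\Sigma\setminus T_0')}\longrightarrow0.$$
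This contradiction shows that $\zeta\in U$. ∎

**Proof of Theorem C.** Let $m=\dim X$, and choose $p\in X'$ with $d(f|_{X'})(p)\ne0$. Choose linear maps $v$ and $v'$ such that $(f,v)|_X$ and $(f,v')|_{X'}$ are locally biholomorphic at $p$. Let $X^\circ\subset X$ be the set where the first map is locally biholomorphic. Let $Y\subset X'\cap X^\circ$ be the set where the second is. By (S2) and (S3), $X^\circ$ and $Y$ are slow manifolds containing $p$.

Let $Z$ be the component through $(p,p)$ of
$$\{(x,x')\in X^\circ\times Y:f(x)=f(x')\}.$$
Since $d(f|_Y)$ never vanishes, $Z$ is a slow manifold and the projection $q:Z\to X^\circ$ is a submersion. By Lemma 3.1, $q(Z)$ has full measure in $X^\circ$, hence in $X$.

Define
$$W=\{((x,x'),y,t)\in Z\times X^\circ\times\mathbb C:\ f(y)=f(x),\ v(y)=(1-t)v(x)+tv(x')\}.$$
Since $(f,v)$ is locally biholomorphic on $X^\circ$, the set $W$ is a closed submanifold of the Stein manifold $Z\times X^\circ\times\mathbb C$, and its projection to $Z\times\mathbb C$ is a local biholomorphism.

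For fixed $(x,x')$, the fibre of $W\to Z$ is the zero set of a slow submersion on $X^\circ\times\mathbb C$. Its components are therefore slow curves, and are parabolic by Proposition 2.2.

There are two holomorphic sections, given by $(y,t)=(x,0)$ and $(y,t)=(x',1)$. Over $(p,p)$, both lie on the connected curve $\{p\}\times\mathbb C$. By Lemma 3.2, they lie in the same component for almost every $(x,x')\in Z$. Projecting a path between them to the $y$-coordinate joins $x$ to $x'\in X'$ inside $X\cap\{f=f(x)\}$.

Since $q$ is a submersion whose image has full measure, Fubini's theorem now gives a null set $E\subset X$ with the following property. For every $x\notin E$, the component of $X\cap\{f=f(x)\}$ through $x$ meets $X'$.

Almost every $\lambda$ is a regular value of $f|_X$, by Sard's theorem. Cover the regular points by countably many charts in which $f$ is a coordinate. Fubini's theorem shows that, for almost every $\lambda$, the set $E\cap\{f=\lambda\}$ is null in the fibre (empty if $m=1$). A component of a regular fibre is a nonempty open subset of that fibre, so it is not contained in $E$. It therefore meets $X'$. ∎

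## 4. Proof of Theorem A

A *chain* is an increasing sequence $\mathcal X=(X_n)_{n\ge1}$ of slow manifolds, each lying in some $\mathbb C^N\subset\mathbb C^\infty$. Write $|\mathcal X|=\bigcup_nX_n$. Write $\mathcal Y\preceq\mathcal X$ if every member of $\mathcal Y$ is contained in some member of $\mathcal X$. Deleting finitely many members of a chain changes neither its union nor these relations.

A *tower* is a sequence of chains $\mathcal X^1\succeq\mathcal X^2\succeq\cdots$. A tower $\mathcal T'$ *refines* a tower $\mathcal T$ if for every chain $\mathcal X$ of $\mathcal T$ there is a chain $\mathcal Y$ of $\mathcal T'$ with $\mathcal Y\preceq\mathcal X$. Refinement is transitive. A tower *decides* $f\in\mathcal A$ if $f$ is constant on $|\mathcal X|$ for one of its chains $\mathcal X$.

**Lemma 4.1.** *For every $f\in\mathcal A$, every tower has a refinement that decides $f$.*

*Proof.* Let the tower consist of the chains $\mathcal X^k=(X^k_n)_n$, and suppose it does not already decide $f$. After deleting finitely many members of each chain, we may assume that $f$ is nonconstant on every $X^k_1$.

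The set $f(X^1_1)$ is open, so it has positive measure. Sard's theorem and countably many applications of Theorem C give $\lambda\in f(X^1_1)$ such that:

1. $\lambda$ is a regular value of $f$ on every $X^k_n$;
2. whenever $X^{k+1}_1\subset X^k_n$, every component of $X^k_n\cap\{f=\lambda\}$ meets $X^{k+1}_1$.

We choose points $x_k\in X^k_1\cap\{f=\lambda\}$ recursively, starting with any $x_1$. Given $x_k$, let $Y^k_n$ be the component of $X^k_n\cap\{f=\lambda\}$ through $x_k$. By condition 1 and (S2), $\mathcal Y^k=(Y^k_n)_n$ is a chain, and $\mathcal Y^k\preceq\mathcal X^k$. Choose $m$ with $X^{k+1}_1\subset X^k_m$. By condition 2, we can choose
$$x_{k+1}\in Y^k_m\cap X^{k+1}_1.$$

We check that $\mathcal Y^{k+1}\preceq\mathcal Y^k$. Given $n$, choose $m'\ge m$ with $X^{k+1}_n\subset X^k_{m'}$. Then $Y^{k+1}_n$ is a connected subset of $X^k_{m'}\cap\{f=\lambda\}$, and it contains the point $x_{k+1}\in Y^k_{m'}$. Hence $Y^{k+1}_n\subset Y^k_{m'}$.

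Thus $(\mathcal Y^k)_k$ is a refining tower, and $f=\lambda$ on each of its chains. ∎

**Lemma 4.2.** *If $\mathcal T_1,\mathcal T_2,\dots$ are towers, each refining the preceding one, then some tower refines them all.*

*Proof.* Recursively choose a chain $\mathcal Z^k$ of $\mathcal T_k$ that lies below the $k$-th chains of $\mathcal T_1,\dots,\mathcal T_k$ and, if $k>1$, below $\mathcal Z^{k-1}$. This is possible because $\mathcal T_k$ is decreasing and refines the earlier towers. The tower $(\mathcal Z^k)_k$ has the required property. ∎

An element of $\mathcal A$ is determined by countably many Taylor coefficients, so $\mathcal A$ has cardinality $2^{\aleph_0}$. By CH, we may write
$$\mathcal A=\{f_\alpha:\alpha<\omega_1\}.$$
This is the only use of CH.

Given $(c_j)$, let $\mathcal T_0$ be the tower defined by
$$X^k_n=\{z\in\mathbb C^{k+n}:z_1=c_1,\dots,z_k=c_k\}.$$
Use Lemma 4.1 at successor ordinals, and Lemma 4.2 along a cofinal sequence at countable limit ordinals. We obtain towers $\mathcal T_\alpha$, for $\alpha<\omega_1$, such that each refines all earlier ones and $\mathcal T_{\alpha+1}$ decides $f_\alpha$.

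Let $\mathcal B$ be the family of the sets $|\mathcal X|$, where $\mathcal X$ ranges over all chains of all these towers. Its members are nonempty, and the intersection of any two contains a third. Every $f\in\mathcal A$ is constant on some member of $\mathcal B$. The constant is unique, and we call it $\chi(f)$.

For any finitely many elements of $\mathcal A$, there is a point of $\mathbb C^\infty$ at which all of them take their $\chi$-values. Therefore $\chi$ is linear and multiplicative, and $\chi(1)=1$. The choice of $\mathcal T_0$ gives $\chi(z_j)=c_j$.

Finally, take $c_j=1$ for all $j$. Since $z_j\to0$ in $\mathcal A$, the resulting character is discontinuous. ∎

## 5. Proof of Theorem B

Let
$$S=\{b\in B:\text{ there are }a_i\to0\text{ in }A\text{ with }\theta(a_i)\to b\}$$
be the separating space of $\theta$. It is a closed two-sided ideal, since $\theta$ is onto. By the closed graph theorem, $\theta$ is continuous exactly when $S=0$.

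Adjoining identities to $A$ and $B$ preserves the hypotheses and leaves $S$ unchanged. The idempotent $u$ will lie in $S$, so we may assume that the algebras and $\theta$ are unital.

Use the Arens–Michael representation $B=\varprojlim B_n$ [M]. Here $B_n$ is the unital Banach algebra associated with the $n$-th member of an increasing defining sequence of submultiplicative seminorms $\|\cdot\|_n$. Let $\pi_n:B\to B_n$ be the canonical map, and let $\sigma_n(b)$ be the spectrum of $\pi_n(b)$. An element of $B$ is invertible exactly when all its images are invertible. Semisimplicity therefore gives:
$$\text{if }x\ne0,\text{ then }1\in\sigma_n(yx)\text{ for some }y\in B\text{ and some }n.\tag{3}$$

The first step is a gliding-hump argument modelled on the stability lemmas of Jewell–Sinclair [JS] and Thomas [T]. We apply it to approximate eigenvectors.

**Lemma 5.1.** *For every $b\in S$ and every $n$, the set $\sigma_n(b)$ is finite.*

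*Proof.* Otherwise its boundary contains distinct nonzero points $\lambda_1,\lambda_2,\dots$. Each $\pi_n(b)-\lambda_k$ is a topological divisor of zero. Choose unit vectors $\xi_{k,i}\in B_n$ with $(\pi_n(b)-\lambda_k)\xi_{k,i}\to0$ as $i\to\infty$. Define seminorms on $B$ by
$$N_k(y)=\limsup_i\|\pi_n(y)\xi_{k,i}\|\le\|y\|_n.$$
For every polynomial $P$,
$$N_k(yP(b))=|P(\lambda_k)|\,N_k(y).\tag{4}$$
In particular, $N_k(b)=|\lambda_k|>0$. All scalar multiples of $b$ lie in $S$, so $N_k\circ\theta$ is unbounded on every neighbourhood of $0$ in $A$.

Choose $a\in A$ with $\theta(a)=b$. Let $|x|$ denote the distance from $x$ to $0$ in a complete translation-invariant metric on $A$. For $0\le l<k$, put
$$P_{l,k}(t)=\prod_{l<j<k}(t-\lambda_j).$$
Since $P_{0,k}(\lambda_k)\ne0$, we can recursively choose $a_k\in A$ such that
$$|a_kP_{l,k}(a)|\le2^{-k}\qquad(0\le l<k)$$
and
$$N_k\big(\theta(a_k)P_{0,k}(b)\big)\ge k+\sum_{j<k}\|\theta(a_j)P_{0,j}(b)\|_n.$$
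The series $t_l=\sum_{k>l}a_kP_{l,k}(a)$ converge in $A$, and
$$t_0=\sum_{j\le k}a_jP_{0,j}(a)+t_kP_{0,k+1}(a).$$
Apply $\theta$ to this finite identity. By (4), the seminorm $N_k$ vanishes on the image of the last term. Hence
$$\|\theta(t_0)\|_n\ge N_k(\theta(t_0))\ge k$$
for every $k$, which is impossible. ∎

Lemma 5.1 has two consequences.

**(I)** *If $b\in S$ and $1\in\sigma_n(b)$ for some $n$, then $bBb$ contains a nonzero idempotent.*

For each $m$, apply to $\pi_m(b)$ the holomorphic function that equals $t^{-2}$ near $1$ and vanishes near the other points of the finite set $\sigma_m(b)$. The resulting elements are compatible, so they define an element $v\in B$. Each $\pi_m(bvb)$ is the Riesz idempotent of $\pi_m(b)$ at $1$, and this is nonzero for $m=n$.

**(II)** *For each $n$, the ideal $S$ contains no infinite sequence of pairwise orthogonal idempotents $f_k$ with all $\pi_n(f_k)\ne0$.*

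Otherwise, choose distinct $\varepsilon_k>0$ with $\|\varepsilon_kf_k\|_k\le2^{-k}$. Then $b=\sum_k\varepsilon_kf_k$ lies in $S$, and $bf_k=\varepsilon_kf_k$. So $\sigma_n(b)$ is infinite, contrary to Lemma 5.1.

**Lemma 5.2.** *If $S\ne0$, then $S$ contains a nonzero idempotent $e$ with $eBe=\mathbb Ce$.*

*Proof.* By (3) and (I), there are an index $n$ and an idempotent in $S$ with nonzero image in $B_n$. Fix this $n$. For idempotents, write $g\le f$ if $gf=fg=g$.

For $m\ge n$, call an idempotent $f\in S$ *$m$-minimal* if $\pi_n(f)\ne0$ and every idempotent $g\le f$ satisfies $\pi_m(g)\in\{0,\pi_m(f)\}$.

Every idempotent $f\in S$ with $\pi_n(f)\ne0$ dominates an $m$-minimal one. Indeed, if $f$ is not $m$-minimal, split it into orthogonal idempotents $f'+f''$, both nonzero in $B_m$ and labelled so that $\pi_n(f')\ne0$. Repeat with $f'$. By (II), the process stops.

We can therefore choose $e_n\ge e_{n+1}\ge\cdots$ with each $e_m$ being $m$-minimal. For $k\ge m$ we have $\pi_m(e_k)\ne0$, and hence $\pi_m(e_k)=\pi_m(e_m)$. Thus the sequence converges to an idempotent $e\in S$, with $e\le e_m$ and $\pi_m(e)=\pi_m(e_m)$.

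If $g\le e$, then $\pi_m(g)\in\{0,\pi_m(e)\}$ for every $m\ge n$. Which alternative holds is determined by $\pi_n(g)$. Therefore $0$ and $e$ are the only idempotents of $eBe$.

Let $0\ne x\in eBe$. By (3), there are $y$ and $m$ with $1\in\sigma_m(yx)$. Since $yx=(yx)e$, the element $b=eyx\in eBe$ also has $1\in\sigma_m(b)$. By (I), $e\in bBb$, so $x$ is left invertible in $eBe$. Hence $eBe$ is a division algebra.

Finally, for $x\in eBe$, choose a spectral value $\mu$ of $\pi_n(x)$ in the Banach algebra $\pi_n(e)B_n\pi_n(e)$. Then $x-\mu e$ is not invertible in $eBe$, so $x=\mu e$. ∎

**Completion of the proof.** Suppose $\theta$ is discontinuous. Take $e$ from Lemma 5.2, and choose $n$ with $\pi_n(e)\ne0$.

Multiplication gives a bilinear pairing $eB\times Be\to\mathbb Ce$. It is nondegenerate. For example, if $x\in Be$ and $eBx=0$, then $xBx=0$, so $x=0$ by semisimplicity. The other side is symmetric.

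We construct $x_i\in Be$ and $y_i\in eB$ with $y_ix_j=\delta_{ij}e$. Suppose $k\ge0$ pairs have been chosen and some $x\in Be$ is outside the span of $x_1,\dots,x_k$. Put
$$x_{k+1}=x-\sum_{i\le k}x_iy_ix\ne0.$$
Choose $y\in eB$ with $yx_{k+1}=e$, and put $y_{k+1}=y-\sum_{i\le k}yx_iy_i$.

The elements $x_iy_i$ are orthogonal idempotents in $S$. They are nonzero in $B_n$, because $e=y_i(x_iy_i)x_i$. By (II), the construction stops after finitely many steps, say $d$.

Then $(x_i)$ is a basis of $Be$, and by nondegeneracy $(y_i)$ is a basis of $eB$. The elements $x_iy_j$ are matrix units spanning the ideal $I$ generated by $e$. Thus $I\cong M_d(\mathbb C)$ and $I\subset S$.

The identity $u$ of $I$ is central in $B$, since $ub=ubu=bu$ for all $b\in B$. Also $I=uB$. As $u\in S$, there are $a_i\to0$ with $u\theta(a_i)\to u\ne0$. This proves the first assertion of Theorem B, and with it the case where $B$ has no nonzero finite-dimensional ideal.

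If $\ker\theta$ is closed, pass to the $F$-algebra $A/\ker\theta$ and so assume that $\theta$ is bijective. Were $\theta$ discontinuous, we would obtain $I=uB$ as above. The space $\theta^{-1}(I)$ is finite-dimensional, so $\theta$ is continuous on it. Hence
$$a\longmapsto u\theta(a)=\theta\big(\theta^{-1}(u)\,a\big)$$
is continuous, a contradiction.

Apply this to the identity map from $B$, with any other $F$-algebra topology, to $B$ with its given topology. That map is continuous, and the open mapping theorem shows that the two topologies coincide. ∎
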